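\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\n}{\mathfrak n}
\newcommand{\h}{\mathfrak h}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\f}{\mathfrak f}
\newcommand{\jj}{\mathfrak j}
\newcommand{\dd}{\mathfrak d}
\newcommand{\OO}{\mathcal O}
\newcommand{\ot}{\otimes}
\newcommand{\bt}{\boxtimes}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Hopf}{\mathrm{Hopf}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Cotor}{\operatorname{Cotor}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title{A Lie correspondence for character Hopf algebras}
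\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider connected graded Hopf algebras with a diagonal braiding $(p_{ij})$ such that the products $p_{ij}p_{ji}$ generate a torsion-free group. We prove that they form a category equivalent to a category of graded Lie bialgebras. The parameters are complex numbers, and need not be formal or transcendental. The equivalence preserves Hilbert series, homology, primitive elements and categories of modules. In particular every Nichols algebra of this kind is the quantification of the positive part of a contragredient Lie superalgebra. We also obtain a character Hopf algebra with four skew primitive generators and infinite combinatorial rank, which answers a question of Kharchenko.
\end{abstract}

\maketitle

\section{Introduction}

The quantum enveloping algebras of Drinfeld and Jimbo are attached to Kac--Moody algebras. They belong to the much larger class of character Hopf algebras, which are generated by an abelian group and by skew primitive elements on which the group acts through characters. Kharchenko \cite{Kh} proposed to regard the members of this class as quantifications of Lie algebras. His construction starts from a presentation of a Lie algebra and replaces the Lie operation by a skew commutator with parameters $p_{ij}$. He noted that the result depends on the presentation, so that the construction is not a functor. He asked which Hopf algebras come from Lie algebras, how closely their PBW bases and skew primitive elements follow the Lie algebra, and whether the combinatorial rank can be infinite.

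We show that for homogeneous Hopf algebras there is a functor, and that it is an equivalence of categories. The only hypothesis is that the numbers $p_{ij}p_{ji}$, including those with $i=j$, generate a torsion-free group. Nothing is assumed about growth, root systems or generation by primitive elements. The Lie algebras that occur are exactly those with a cobracket compatible with a logarithm of the braiding.

Over $\C[[\hbar]]$, quantization of Lie bialgebras is an equivalence by the work of Etingof and Kazhdan \cite{EK2}. Its applications to generalized Kac--Moody algebras \cite{EK6} and to superalgebras \cite{Ge} concern a formal or generic parameter, and do not reach a given value such as $q=2$. Varchenko \cite{Va} compared classical and quantum contravariant forms by means of hypergeometric integrals. For Kac--Moody algebras and their integrable modules, every $q$ that is not a root of unity can be treated with the Weyl group, see Tanisaki \cite{Ta}; this tool is not available in general. When all $p_{ij}p_{ji}=1$, our equivalence is essentially the graded case of a theorem of Etingof and Gelaki \cite{EG}. We know of no earlier equivalence for other numerical parameters.

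In the second section we give the definitions and state the main result, Theorem \ref{main}. In the third section we show that the hypothesis on the parameters excludes resonances of the Casimir operator.

In the fourth section we construct a braiding from the Stokes matrices of an equation with an irregular singular point. This construction is due to Toledano Laredo \cite{TL}, and to Xu and Toledano Laredo \cite{Xu,TLX}; we give the proofs in the generality needed here. The additional step is Lemma \ref{liou}. It uses Liouville's theorem to show that classical and quantum singular vectors are the same vectors. This replaces the reduction modulo $\hbar$ on which the formal theory relies.

In the fifth section we build the Hopf algebra from this braiding, using Verma modules as in \cite{EK2}. In the sixth we prove that every Hopf algebra is obtained. The induction used there imitates the gluing of perverse sheaves \cite{MV}, and was suggested by the description of graded bialgebras in \cite{KS}.

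The seventh section contains the consequences for Nichols algebras and quantum Lie operations. In the eighth we show that the combinatorial rank is an invariant of the Lie bialgebra, and that it can be infinite.

The method has limits. It does not cover general roots of unity or inhomogeneous relations. The functor is also transcendental, so its effect on a relation is not, in general, a literal substitution of skew commutators. We return to these points in the last section.

\section{Braided Hopf algebras and Lie bialgebras}

The ground field is $\C$. Let $\Lambda$ be a finitely generated abelian group and $p:\Lambda\times\Lambda\to\C^*$ a bicharacter. Fix a homomorphism $d:\Lambda\to\mathbb R$ with finite kernel. In a $\Lambda$-graded space $X$, the elements of $X_\lambda$ have \emph{weight} $\lambda$ and \emph{degree} $d(\lambda)$. We call $X$ \emph{admissible} if $\sum_{d(\lambda)\le c}\dim X_\lambda<\infty$ for all $c$. Admissible spaces form a braided category, with
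\[
c_0(x\ot y)=p(\lambda,\mu)\,y\ot x,\qquad x\in X_\lambda,\ y\in Y_\mu .
\]
Let $\Hopf_p$ be the category of Hopf algebras $R=\C\oplus R_+$ in this braided category such that $R_+$ has positive degrees.

\begin{example}\label{ex1}
Let $\Lambda=\Z^\theta$ with basis $\alpha_i$, and put $p_{ij}=p(\alpha_i,\alpha_j)$. Take the $d(\alpha_i)$ positive and rationally independent. Let $V$ have a basis $x_i$ of weights $\alpha_i$. The free algebra $T(V)$, with the $x_i$ primitive, belongs to $\Hopf_p$. So do its homogeneous Hopf quotients, the smallest of which on these generators is the Nichols algebra $\mathcal B(V)$. Their biproducts with a group algebra $\C[G]$ are the constitution homogeneous character Hopf algebras of \cite{Kh}.

Any character Hopf algebra with finitely many skew primitive generators is filtered by the degree in these generators. The associated graded algebra is again the biproduct of an object of $\Hopf_p$, now with $\Lambda\subset G\times G^*\times\Z$.
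\end{example}

\begin{definition}
A \emph{logarithm} of $p$ is a symmetric bilinear form $t:\Lambda\times\Lambda\to\C$ such that
\[
e^{2\pi i\,t(\alpha,\beta)}=p(\alpha,\beta)p(\beta,\alpha),\qquad \Gamma\cap\Z=0,
\]
where $\Gamma$ is the additive group generated by the values of $t$.
\end{definition}

A logarithm exists if and only if the group generated by all $p(\alpha,\beta)p(\beta,\alpha)$ is torsion-free. Indeed, such a group is free abelian, and it suffices to choose logarithms of a basis. Conversely, if $t$ exists, the group is isomorphic to $\Gamma$.

Fix a logarithm $t$ and put $\varepsilon=p\,e^{-\pi it}$. Then $\varepsilon(\alpha,\beta)\varepsilon(\beta,\alpha)=1$, so $\varepsilon$ defines a symmetric braiding $\tau$, and $c_0=\tau e^{\pi it}$. Here $t$ also denotes the operator that multiplies $X_\lambda\ot Y_\mu$ by $t(\lambda,\mu)$. Lie algebras and exterior powers are taken with respect to $\tau$, and we suppress the factors $\varepsilon$ in formulae. Thus our Lie algebras are coloured Lie superalgebras. Up to a cocycle twist they are ordinary Lie superalgebras \cite{Sc}.

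\begin{definition}
A \emph{$t$-Lie bialgebra} is an admissible space $\n$ of positive degrees with a Lie bracket and a Lie cobracket $\delta$, both of weight zero, such that
\begin{equation}\label{bi}
\delta[x,y]=\ad_x\delta y-\ad_y\delta x+t(\alpha,\beta)(x\ot y-y\ot x),
\qquad x\in\n_\alpha,\ y\in\n_\beta .
\end{equation}
These form a category $\Lie_t$. An element $x$ is \emph{primitive} if $\delta x=0$.
\end{definition}

These objects are braided Lie bialgebras in the sense of Majid \cite{Ma}, and we recall two standard reformulations. Choose a finite dimensional space $\h$ with a nondegenerate symmetric form, and an additive map $\alpha\mapsto h_\alpha\in\h$ with $(h_\alpha,h_\beta)=t(\alpha,\beta)$. Let $h\in\h$ act in weight $\alpha$ by $(h,h_\alpha)$.

First, \eqref{bi} says that $\h\ltimes\n$ is a Lie bialgebra in the usual sense. Its cobracket is zero on $\h$ and is $\delta x+\frac12(x\ot h_\alpha-h_\alpha\ot x)$ on $\n_\alpha$. It follows that the free Lie algebra on an admissible Lie coalgebra of positive degrees is a $t$-Lie bialgebra. Indeed, a $1$-cocycle can be prescribed on free generators, and the co-Jacobi expression is again a $1$-cocycle.

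Second, the double
\[
\dd=\n^*\oplus\h\oplus\n
\]
is a Lie algebra with a nondegenerate invariant form. Here $\n^*$ is the graded dual, with the bracket given by $(x,[e,e'])=(\delta x,e\ot e')$. Conversely, the positive part of any graded Lie algebra of this shape is a $t$-Lie bialgebra. Let $\OO=\OO(\n)$ be the category of admissible graded $\dd$-modules on which $\h$ acts through the weights as above.

\begin{example}\label{ex2}
In the setting of Example \ref{ex1}, the free Lie algebra $\f$ on primitive generators $x_i$ belongs to $\Lie_t$. By \eqref{bi} its cobracket depends linearly on the numbers $t_{ij}=t(\alpha_i,\alpha_j)$.

Let $\n(t)$ be the positive part of the contragredient Lie superalgebra with symmetric matrix $(t_{ij})$ and parities $\varepsilon(\alpha_i,\alpha_i)$. That algebra has an invariant form \cite{Ka}, so $\n(t)\in\Lie_t$. Both $\n(t)$ and $\n(t)^*$ are generated by their components of weights $\pm\alpha_i$.
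\end{example}

\begin{theorem}\label{main}
Let $t$ be a logarithm of $p$. There is an equivalence of categories $Q:\Lie_t\to\Hopf_p$ with the following properties.

$1.$ $Q(\n)=U(\n)$ as graded spaces, and $Q(f)=U(f)$ as linear maps.

$2.$ For all $k$ there are isomorphisms of graded spaces
\[
\Tor_k^{Q(\n)}(\C,\C)\cong H_k(\n,\C),\qquad
\Cotor^k_{Q(\n)}(\C,\C)\cong H^k(\n^*,\C).
\]

$3.$ The category $\OO(\n)$, with the Knizhnik--Zamolodchikov associator and braiding, is braided equivalent to the category of admissible Yetter--Drinfeld modules over $Q(\n)$. This equivalence does not change the underlying graded spaces.
\end{theorem}

For $k=1$ the spaces in the second statement are those of generators and of primitive elements. The space $\Tor_2$ is that of minimal defining relations. The proof occupies the next four sections.

\section{The Casimir operator}

Let $f_a$ and $e^a$ be dual homogeneous bases of $\n$ and $\n^*$. A vector is \emph{singular} if it is killed by $\n^*$. For $Y\in\OO$ put $\pi^*(y)=\sum f_a\ot e^ay$. The brackets between $\n^*$ and $\n$ amount to the formula
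\begin{equation}\label{dy}
\pi^*(xy)=(\ad_x\ot1+1\ot x)\pi^*(y)-\sum x'\ot x''y-t(\alpha,\mu)\,x\ot y,
\end{equation}
where $x\in\n_\alpha$, $y\in Y_\mu$ and $\delta x=\sum x'\ot x''$.

We write $X\bt Y$ for the tensor product of $\dd$-modules. The Casimir operator
\[
\Omega=t+\sum_a(f_a\ot e^a+e^a\ot f_a)
\]
is a natural endomorphism of $X\bt Y$. On multiple products the operators $\Omega_{jk}$ satisfy the infinitesimal braid relations.

Let $M(\lambda)$ be the module induced from the character $\lambda$ of $\h\oplus\n^*$. Let $N(\lambda)$ be the graded dual of the module induced from the character $-\lambda$ of $\h\oplus\n$, and let $\zeta_\lambda$ be its canonical functional of weight component $\lambda$. Both modules have the graded dimension of $U(\n)$, shifted by $\lambda$. Morphisms $M(\lambda)\to X$ correspond to singular vectors in $X_\lambda$. Morphisms $g:X\to N(\lambda)$ correspond, through $\zeta_\lambda g$, to functionals on $(X/\n X)_\lambda$. We put $M=M(0)=U(\n)v$, $N=N(0)$ and $\zeta=\zeta_0$.

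Let $f:\n\to\n'$ be a morphism. A graded map $g:X\to X'$, where $X\in\OO(\n)$ and $X'\in\OO(\n')$, is a \emph{map over $f$} if
\[
g(xy)=f(x)g(y),\qquad \pi^*g=(f\ot g)\pi^* .
\]
A tensor product of maps over $f$ is a map over $f$, and it intertwines $\Omega$. By \eqref{dy} and induction, $f_M=U(f):M\to M'$ is a map over $f$. Dually, so is $f_N=U(f^*)^*:N\to N'$.

\begin{lemma}\label{eig}
For all $X,Y\in\OO$ the eigenvalues of $\Omega$ on $X\ot Y$ belong to $\Gamma$.
\end{lemma}

\begin{proof}
Put $C=\sum f_ae^a$. By \eqref{dy},
\[
C(xy)=xC(y)-t(\alpha,\mu)xy-\sum x'x''y .
\]
Also $CY\subset\n Y$. So $C$ preserves the filtration $\n^kY$, which is finite in each weight. In $\n^kY/\n^{k+1}Y$ the class of any product $x_1\cdots x_ky$ of homogeneous elements is an eigenvector, with eigenvalue in $\Gamma$. Thus the eigenvalues of $C$ lie in $\Gamma$.

In any bounded range of degrees, $X$ has a finite filtration by quotients of modules $M(\lambda)$. So we may assume that $X=M(\lambda)$, with generator $v_\lambda$. Put $Z=X\bt Y$. Since $\Omega$ commutes with $\n$, its eigenvalues on $Z$ occur on $Z/\n Z$. This quotient is spanned by $v_\lambda\ot Y$, and for $y\in Y_\mu$ we have
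\[
\Omega(v_\lambda\ot y)=t(\lambda,\mu)v_\lambda\ot y+\sum f_av_\lambda\ot e^ay
\equiv v_\lambda\ot(t(\lambda,\mu)-C)y \pmod{\n Z}.\qedhere
\]
\end{proof}

\section{The Stokes braiding}

Let $D$ act in weight $\lambda$ as $-i\,d(\lambda)$, and let $D_j$ denote this operator on the $j$-th factor of a tensor product. On each weight space of $X\ot Y$, which is finite dimensional, consider the equation
\begin{equation}\label{ode}
\psi'(z)=\Bigl(D_1+\frac{s\Omega}{z}\Bigr)\psi(z),\qquad s\in\C .
\end{equation}
We need the value $s=1$; other values serve for analytic continuation. The block diagonal part of $\Omega$ with respect to $D_1$ is $t$. It is a scalar on each block, because $t$ vanishes on torsion.

We use three classical facts.

(a) Equation \eqref{ode} has a unique fundamental solution
\[
\Psi^\infty=F_\infty(z)e^{D_1z}z^{st},\qquad |\arg z|<\pi,
\]
with $F_\infty=1+O(1/z)$ at infinity in every closed subsector. It is holomorphic in $s$. See \cite{BJL,Bo}.

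(b) If no two eigenvalues of $s\Omega$ differ by a nonzero integer, there is a unique fundamental solution $\Psi^0=F_0(z)z^{s\Omega}$ with $F_0$ entire and $F_0(0)=1$. It is holomorphic in $s$ on this domain.

(c) Under the same condition on $\Omega_{12}$ and $\Omega_{23}$, Drinfeld's associator $\Phi=\Phi_{\rm KZ}(s\Omega_{12},s\Omega_{23})$ is defined, invertible and holomorphic in $s$. For small $s$, the pair $(\Phi,\tau e^{\pi is\Omega})$ satisfies the pentagon and hexagon identities \cite{Dr}.

On a given weight space the excluded values of $s$ form a discrete set. By Lemma \ref{eig} this set does not contain $1$. So identities proved for small $s$ hold at $s=1$. In particular $\Phi$ and $\tau e^{\pi i\Omega}$ make $\OO$ a braided category. This is the structure meant in Theorem \ref{main}.

Define invertible operators $J_{X,Y}$ on $X\ot Y$ by
\[
\Psi^\infty=\Psi^0J_{X,Y}.
\]
By uniqueness of the two solutions, $J$ is natural for morphisms and for maps over $f$. It is the identity if one factor is the trivial module. Replacing $D_1$ by $-D_2$ in \eqref{ode} multiplies both solutions by the same scalar function, and does not change $J$ or $F_\infty$.

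\begin{lemma}\label{twist}
$\Phi\,J_{X\bt Y,Z}(J_{X,Y}\ot1)=J_{X,Y\bt Z}(1\ot J_{Y,Z})$.
\end{lemma}

\begin{proof}
We may assume that $s$ is small. On a weight space of $X\ot Y\ot Z$ consider the system
\[
\partial_a\psi=\Bigl(D_1+\frac{s\Omega_{12}}a+\frac{s\Omega_{13}}{a+b}\Bigr)\psi,\qquad
\partial_b\psi=\Bigl(-D_3+\frac{s\Omega_{23}}b+\frac{s\Omega_{13}}{a+b}\Bigr)\psi
\]
for $a,b>0$. It is flat, since $[D_1+D_3,\Omega_{13}]=0$. Let $G_1$ and $G_2$ be the fundamental solutions asymptotic to
\[
a^{s\Omega_{12}}b^{s(\Omega_{13}+\Omega_{23})}\quad(a\ll b\ll1),\qquad
b^{s\Omega_{23}}a^{s(\Omega_{12}+\Omega_{13})}\quad(b\ll a\ll1).
\]
After blow-up of the origin, the terms with $D_j$ vanish on the exceptional line. Hence $G_1=G_2\Phi$, as for the usual Knizhnik--Zamolodchikov equation. We must show that
\[
\psi_1=G_1J_{X\bt Y,Z}(J_{X,Y}\ot1),\qquad \psi_2=G_2J_{X,Y\bt Z}(1\ot J_{Y,Z})
\]
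are equal.

We need an elementary estimate. Suppose that $U'=KU$ for large $b$. Suppose that $K=\sum e^{i\kappa b}k_\kappa(b)$ is a finite sum over nonzero real $\kappa$, with $k_\kappa=O(b^{-7/8})$ and $k'_\kappa=O(b^{-15/8})$. Then $U$ has a limit $U_\infty$, and
\begin{equation}\label{est}
U(b)=\bigl(1+O(b^{-3/4})\bigr)U_\infty .
\end{equation}
Indeed, put $P=\sum e^{i\kappa b}k_\kappa/(i\kappa)$. Then $W=(1+P)^{-1}U$ satisfies $W'=O(b^{-7/4})W$. The constants in \eqref{est} depend only on those in the hypotheses.

Put
\[
E=e^{-D_3b}\,b^{st_{23}}(a+b)^{st_{13}},\qquad
E_0(a)=e^{(D_1-D_3)a}a^{s(t_{12}+t_{23})}(2a)^{st_{13}} .
\]
Take $s$ so small that $E^{\pm1}$ and $E_0(b)^{\pm1}$ are $O(b^{1/16})$ for $0\le a\le b$. The operators $\Omega_{13}-t_{13}$ and $\Omega_{23}-t_{23}$ have no block diagonal part with respect to $D_3$. So for any solution $\psi$, the estimate \eqref{est} applies to $U=E^{-1}\psi$ as a function of $b$. It is uniform for $0<a\le b$, and also for bounded complex $a$.

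Put $L(a)=\lim_{b\to\infty}E^{-1}\psi$. The operator $\Omega_{12}$ commutes with $D_3$ and with $t_{13}+t_{23}$. Passing to the limit in the first equation of the system, we find that $L$ solves \eqref{ode} for the pair $(X,Y)$.

Now take $\psi=G_1J_{X\bt Y,Z}$. At $a=0$ the second equation is the two-point equation for $(X\bt Y,Z)$, and $J_{X\bt Y,Z}$ commutes with $\Omega_{12}$. Hence $\psi=F(a,b)a^{s\Omega_{12}}$, where $F$ is holomorphic in $a$ near $0$, and $F(0,b)$ is the solution of that equation normalized at infinity. Therefore $\lim_b E^{-1}F$ is holomorphic near $a=0$ and equals $1$ at $a=0$. This says that $L=\Psi^0_{X,Y}$.

It follows that $\lim_bE^{-1}\psi_1=\Psi^\infty_{X,Y}(a)$. Using \eqref{est} at $b=a$, together with (a), we get
\[
\psi_1(a,a)=\bigl(1+O(a^{-5/8})\bigr)E_0(a).
\]
Exchanging the roles of $a$ and $b$ gives the same formula for $\psi_2$. So the constant matrix $\psi_2^{-1}\psi_1$ equals $1+O(a^{-1/2})$, and is the identity.
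\end{proof}

From now on $s=1$. By the lemma, $J$ makes the forgetful functor on $\OO$ monoidal. We transport the braiding along it:
\[
c_{X,Y}=J_{Y,X}^{-1}\,\tau e^{\pi i\Omega}\,J_{X,Y}:X\ot Y\to Y\ot X .
\]
These maps are natural for morphisms and for maps over $f$. If we identify $X\ot Y$ with $X\bt Y$ by means of $J$, the hexagon identities become
\begin{equation}\label{hex}
c_{X\bt X',Y}=(c_{X,Y}\ot1)(1\ot c_{X',Y}),\qquad
c_{X,Y\bt Y'}=(1\ot c_{X,Y'})(c_{X,Y}\ot1).
\end{equation}

Put $S_{X,Y}=c_0^{-1}c_{X,Y}$, and let $\tilde F(z)=\tau^{-1}F_\infty^{Y,X}(-z)\tau$ for $0<\arg z<2\pi$. After conjugation by $\tau$ and the substitution $z\mapsto-z$, the equation for $(Y,X)$, written with $-D_2$, becomes \eqref{ode}. Its two normalized solutions become $F_0(z)(e^{-\pi i}z)^\Omega$ and $\tilde F(z)e^{D_1z}(e^{-\pi i}z)^t$. The definition of $c$ therefore gives
\begin{equation}\label{stokes}
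F_\infty(z)e^{D_1z}z^t=\tilde F(z)e^{D_1z}z^t\,S_{X,Y},\qquad 0<\arg z<\pi .
\end{equation}
Thus $S_{X,Y}$ is a Stokes matrix.

\begin{lemma}\label{tri}
The operator $S_{X,Y}-1$ strictly lowers the degree of the first factor, and so strictly raises that of the second.
\end{lemma}

\begin{proof}
By \eqref{stokes}, the conjugate of $S_{X,Y}$ by $e^{D_1z}z^t$ tends to $1$ as $z\to i\infty$. On this ray $e^{D_1z}$ acts in weight $\lambda$ as $e^{d(\lambda)|z|}$. So the blocks that raise the degree vanish, and the diagonal blocks are identities.
\end{proof}

\begin{lemma}\label{liou}
$1.$ A homogeneous vector $x\in X$ is singular if and only if $c_{X,M}(x\ot v)=v\ot x$.

$2.$ Let $\eta$ be a homogeneous functional on $Y$. If $\eta(\n Y)=0$, then $(\eta\ot1)c_{X,Y}=(\eta\ot1)c_0$ for all $X$. Conversely, if $(\eta\ot\zeta)c_{N,Y}=(\eta\ot\zeta)c_0$, then $\eta(\n Y)=0$.
\end{lemma}

\begin{proof}
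If $x$ is singular, apply naturality to the morphism $M(\lambda)\to X$ and use Lemma \ref{tri}. If $\eta(\n Y)=0$, do the same with the morphism $Y\to N(\mu)$. It remains to prove the two converses.

Let $w=x\ot y$ be a product of homogeneous vectors. Let $D(w)$ and $t(w)$ be the eigenvalues of $D_1$ and $t$ on $w$. We claim that
\begin{equation}\label{claim}
S_{X,Y}w=w\quad\text{and}\quad S_{Y,X}\tau w=\tau w\qquad\Longrightarrow\qquad\Omega w=t(w)w .
\end{equation}
By \eqref{stokes} for $(X,Y)$ and for $(Y,X)$, the functions $F_\infty(z)w$ and $\tilde F(z)w$ agree in the upper and in the lower half-plane. They glue to a holomorphic function $h$ on $\C^*$. It tends to $w$ at infinity and satisfies
\[
h'=\Bigl(D_1-D(w)+\frac{\Omega-t(w)}z\Bigr)h .
\]
The origin is a regular singular point, so $h$ is meromorphic there. Its order at the origin is an eigenvalue of $\Omega-t(w)$. By Lemma \ref{eig} this order lies in $\Gamma\cap\Z=0$. So $h$ is a bounded entire function, and $h=w$. The equation now gives \eqref{claim}. Applied to the inverse matrices, the same argument proves \eqref{claim} for functionals.

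In statement 1 take $w=x\ot v$. The first hypothesis of \eqref{claim} is assumed, and the second follows from Lemma \ref{tri}. Hence $\sum e^ax\ot f_av=0$. The vectors $f_av$ are linearly independent, so $x$ is singular.

In statement 2 take the functional $\zeta\ot\eta$ on $N\ot Y$. Again the first hypothesis is assumed and the second follows from Lemma \ref{tri}. Hence $\sum\zeta e^a\ot\eta f_a=0$. The functionals $\zeta e^a$ are linearly independent, so $\eta(\n Y)=0$.
\end{proof}

\section{Quantification}

Let $x\in X$ be homogeneous, and let $\xi$ be a functional on a weight space $X_\lambda$, extended by zero. Define an operator $T_{\xi,x}$ on every $Y\in\OO$ by
\[
(1\ot\xi)\,c_{X,Y}(x\ot y)=p(\lambda,\mu)\,T_{\xi,x}y,\qquad y\in Y_\mu .
\]
It is homogeneous and natural in $Y$. We have $T_{\xi g,x}=T_{\xi,gx}$ for every morphism $g$. By Lemma \ref{tri}, either $T_{\xi,x}$ has positive degree or it is the scalar $\xi(x)$. Let $R=\C\oplus R_+$ be the span of all these natural operators.

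We identify $\ot$ with $\bt$ by means of $J$. Then the identities \eqref{hex} read
\begin{align}
T_{\xi\ot\xi',\,x\ot x'}&=p(\lambda,\beta')\,T_{\xi,x}T_{\xi',x'},\label{prod}\\
T_{\xi,x}(y\ot y')&=\sum_jp(\beta_j,\mu)\,T_{x_j^*,x}y\ot T_{\xi,x_j}y' .\label{cop}
\end{align}
Here $x_j$ and $x_j^*$ are dual homogeneous bases for $X$, while $\beta'$ and $\beta_j$ are the weights of $T_{\xi',x'}$ and $T_{\xi,x_j}$. By \eqref{prod}, $R$ is an algebra.

\begin{lemma}\label{size}
We have $R_+Y=\n Y$ for all $Y\in\OO$. The maps $N\to R$, $n\mapsto T_{\zeta,n}$, and $R\to M$, $r\mapsto rv$, are bijective.
\end{lemma}

\begin{proof}
Let $R^\lambda$ be the span of the operators $T_{\zeta_\lambda,n}$ with $n\in N(\lambda)$. The functional $\zeta_\lambda\ot\zeta_\mu$ is supported on the one-dimensional lowest component of $N(\lambda)\bt N(\mu)$. So it factors through a morphism to $N(\lambda+\mu)$, and \eqref{prod} gives $R^\lambda R^\mu\subset R^{\lambda+\mu}$. Each $R^\mu$ contains $1$. Hence all the $R^\lambda$ coincide with $R^0$, which is a subalgebra.

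By Lemma \ref{liou}, the spaces $R^0_+Y$, $R_+Y$ and $\n Y$ have the same annihilator, so they are equal. Taking $Y=M$ and using induction on the degree, we get $M=R^0v$. Thus $N\to R^0\to M$ are surjective. Since $N$ and $M$ have the same graded dimension, both maps are bijective.

It remains to show that every $T_{\xi,x}$ lies in $R^0$. By \eqref{cop}, $r(v\ot x)$ equals $rv\ot x$ plus terms whose first factor has smaller degree. So $J(v\ot X)$ generates $M\bt X$ over $R$, and it spans $(M\bt X)/\n(M\bt X)$. This quotient has the graded dimension of $X$, because $M\bt X$ is free over $U(\n)$ on $v\ot X$. Hence $x\mapsto J(v\ot x)$ is an isomorphism of $X$ onto the quotient.

So for each $\xi$ there is a morphism $g:M\bt X\to N(\lambda)$ with $\zeta_\lambda gJ(v\ot x)=\xi(x)$ for all $x$. Every operator $T_{\xi',v}$ is the scalar $\xi'(v)$. By \eqref{prod} we obtain
\[
T_{\xi,x}=T_{\zeta_\lambda,\,gJ(v\ot x)}\in R^\lambda=R^0.\qedhere
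\]
\end{proof}

\begin{lemma}\label{hopf}
The formulae
\[
\Delta T_{\xi,x}=\sum_jT_{x_j^*,x}\ot T_{\xi,x_j},\qquad
\rho(x)=\sum_jT_{x_j^*,x}\ot x_j
\]
make $R$ an object of $\Hopf_p$, and make every $X\in\OO$ a Yetter--Drinfeld module over $R$. The assignment $Q(\n)=R$ is a functor satisfying statement $1$ of Theorem $\ref{main}$.
\end{lemma}

\begin{proof}
By \eqref{cop}, $\Delta r$ gives the action of $r$ on $Y\ot Y'$ through the braided tensor product algebra $R\ot R$. That algebra acts faithfully on the vector $v\ot v$, by Lemma \ref{size}. So $\Delta$ is well defined and multiplicative. The formulae show that $\Delta$ is coassociative and that $\rho$ is a coaction. A connected graded bialgebra has an antipode, so $R\in\Hopf_p$.

By \eqref{prod}, the coaction on a tensor product is the diagonal one. By the definition of $T$, the map $c_{X,Y}$ is the usual braiding built from the coaction on $X$ and the action on $Y$. It is $R$-linear, since $\tau e^{\pi i\Omega}$ is a morphism in $\OO$. For the regular module $Y=M$, this linearity is the Yetter--Drinfeld condition on $X$.

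For $f:\n\to\n'$ define $Q(f)T_{\zeta,n}=T_{\zeta,f_Nn}$. By naturality of $c$, every map $g$ over $f$ satisfies $g(ry)=(Q(f)r)g(y)$. Taking $g=f_M$ shows that $Q(f)$ is multiplicative, and that it corresponds to $U(f)$ under the identification $R=M$. Taking $g=f_M\ot f_M$ shows that $Q(f)$ preserves $\Delta$.
\end{proof}

\begin{lemma}\label{hom}
For all $X\in\OO$ and all $k$ there are graded isomorphisms
\[
\Tor_k^R(\C,X)\cong H_k(\n,X),\qquad \Cotor^k_R(\C,X)\cong H^k(\n^*,X).
\]
\end{lemma}

\begin{proof}
The module $M\bt X$ maps onto $X$. It is free over $U(\n)$. It is also free over $R$, being $R\ot X$ with the diagonal action. So $X$ has a resolution $P_\bullet$ in $\OO$ that is free over both algebras. By Lemma \ref{size}, the complexes $P_\bullet/R_+P_\bullet$ and $P_\bullet/\n P_\bullet$ are equal.

Dually, $X$ embeds in $N\bt X$, which is the graded dual of a free $U(\n^*)$-module. The map $n\mapsto T_{\zeta,n}$ identifies $N$ with the regular $R$-comodule, so $N\bt X$ is also a cofree comodule. This gives a common coresolution. By Lemma \ref{liou}, its $R$-coinvariants are exactly its singular vectors.
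\end{proof}

\section{Dequantification}

In this section $X_c$ is the component of degree $c$. The degrees in each argument lie in a discrete set bounded below, so we can use induction on $c$.

A \emph{truncated} Lie bialgebra is one whose operations and axioms are given only below, or up to, some total degree. It has a universal extension in $\Lie_t$. To obtain it, take the free Lie algebra on the underlying coalgebra and impose the given brackets. By \eqref{bi}, these relations generate a coideal. If a morphism $f$ is bijective up to some degree, then so is $Q(f)=U(f)$. Thus $Q$ is defined on truncated objects as well.

Let $\n$ be given in degrees less than $c$. Using the bracket and the cobracket, put
\[
\hat\n=\operatorname{coker}\bigl({\textstyle\bigwedge^3}\n\to{\textstyle\bigwedge^2}\n\bigr)_c,\qquad
\check\n=\ker\bigl({\textstyle\bigwedge^2}\n\to{\textstyle\bigwedge^3}\n\bigr)_c .
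\]
The degree $c$ component of the universal extension is $\hat\n$, and its cobracket is a map $\kappa:\hat\n\to\check\n$. By the axioms, an extension of $\n$ to degree $c$ is the same as a factorization
\[
\hat\n\longrightarrow E\longrightarrow\check\n
\]
of $\kappa$ through a finite dimensional $\Lambda$-graded space $E$ of degree $c$. Let $\n_E$ denote the universal extension of the resulting truncated object. The first map has kernel $H_2(\n_E)_c$ and cokernel $H_1(\n_E)_c$. The second has kernel $H^1(\n_E^*)_c$ and cokernel $H^2(\n_E^*)_c$.

Similarly, for $R=Q(\n)$, given in degrees less than $c$, put
\[
\hat R=(R_+\ot_RR_+)_c,\qquad
\check R=\ker\bigl(\bar\Delta\ot1-1\ot\bar\Delta:R_+^{\ot2}\to R_+^{\ot3}\bigr)_c,
\]
where $\bar\Delta$ is the reduced coproduct. In any extension of $R$, the product and coproduct give maps $\hat R\to R_c\to\check R$. Their composite is determined by the lower degrees. Their kernels and cokernels are the degree $c$ parts of $\Tor_2$, $\Tor_1$, $\Cotor^1$ and $\Cotor^2$, in this order.

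\begin{lemma}\label{glue}
Put $W=\bigoplus_{k\ge2}S^k(\n)_c$. There are isomorphisms
\[
\hat R\cong\hat\n\oplus W,\qquad Q(\n_E)_c\cong E\oplus W,\qquad \check R\cong\check\n\oplus W,
\]
natural in $\n$ and $E$. Under them, $\hat R\to Q(\n_E)_c\to\check R$ is the direct sum of $\hat\n\to E\to\check\n$ and the identity of $W$.
\end{lemma}

\begin{proof}
The middle isomorphism is symmetrization in $U(\n_E)$. Under it, the morphisms $\n_{\hat\n}\to\n_E\to\n_{\check\n}$ induce the stated direct sum.

For $E=\hat\n$, the groups $H_1$ and $H_2$ vanish in degree $c$. By Lemma \ref{hom}, the product $\hat R\to Q(\n_{\hat\n})_c$ is bijective. For $E=\check\n$, the groups $H^1$ and $H^2$ vanish in degree $c$. So the coproduct $Q(\n_{\check\n})_c\to\check R$ is bijective. The induced maps preserve products and coproducts, and are identities below degree $c$. This proves the last assertion.
\end{proof}

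\begin{proof}[Proof of Theorem $\ref{main}$]
Statements 1 and 2 are contained in Lemmas \ref{hopf} and \ref{hom}.

Let $B\in\Hopf_p$. Suppose that we have $\n$ and an isomorphism $Q(\n)\cong B$ in degrees less than $c$. By Lemma \ref{glue}, $B_c$ gives a factorization
\[
\hat\n\oplus W\longrightarrow B_c\longrightarrow\check\n\oplus W
\]
of $\kappa\oplus1_W$. Let $E$ be the kernel of the projection $B_c\to W$. Then this factorization is the direct sum of a factorization of $\kappa$ through $E$ and the identity of $W$. So the isomorphism extends to degree $c$, with $\n_E$ in place of $\n$. By induction, $Q$ is essentially surjective.

The functor is faithful, since $Q(f)=U(f)$. Let $g:Q(\n)\to Q(\n')$ be a morphism, and suppose that $g=Q(f)$ below degree $c$. On the outer terms in Lemma \ref{glue}, $g$ then induces maps $\hat f\oplus f_W$ and $\check f\oplus f_W$. Consider
\[
g_c:\n_c\oplus W\to\n'_c\oplus W' .
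\]
Compatibility with the product determines $g_c$ on $W$. Compatibility with the coproduct determines its component in $W'$. Hence $g_c=f_c\oplus f_W$, where $f_c$ is compatible with $\hat f$ and $\check f$. So $f$ extends to degree $c$, and $Q$ is full.

For statement 3, Section 5 provides a braided monoidal functor that is the identity on graded spaces. We repeat the induction for modules, with $\n$ fixed. A truncated module $X$ has a universal extension: induce it from $\h\oplus\n^*$, and impose the given action of $\n$. By \eqref{dy}, these relations generate a $\dd$-submodule over $U(\n)$. An extension of $X$ to degree $c$ is a factorization of a canonical map
\[
\operatorname{coker}\bigl({\textstyle\bigwedge^2}\n\ot X\to\n\ot X\bigr)_c\longrightarrow
\ker\bigl(\n\ot X\to{\textstyle\bigwedge^2}\n\ot X\bigr)_c .
\]
For Yetter--Drinfeld modules, the corresponding spaces are $(R_+\ot_RX)_c$ and the space of $1$-cocycles in $(R_+\ot X)_c$. On both sides, the first map of a factorization is bijective exactly when homology vanishes in degree $c$ for $k=0,1$. The second is bijective exactly when cohomology does. So Lemma \ref{hom} identifies the two pairs of spaces, and the preceding argument applies with $W=0$.
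\end{proof}

\section{Nichols algebras and quantum operations}

We return to Examples \ref{ex1} and \ref{ex2}, and assume that the products $p_{ij}p_{ji}$ generate a torsion-free group. A \emph{bi-ideal} of $\f$ is a homogeneous ideal $\jj$ with $\delta\jj\subset\jj\wedge\f$.

\begin{corollary}\label{lat}
We have $Q(\f)=T(V)$. The map
\[
\jj\longmapsto\ker\bigl(T(V)\to Q(\f/\jj)\bigr)
\]
is an isomorphism from the lattice of bi-ideals of $\f$ onto the lattice of homogeneous Hopf ideals of $T(V)$. In each weight, the primitive elements of $\f/\jj$ and of $Q(\f/\jj)$ form spaces of the same dimension.
\end{corollary}

\begin{proof}
Since $H_1(\f)=V$ and $H_2(\f)=0$, the algebra $Q(\f)$ is free on $V$. Elements of weight $\alpha_i$ are primitive. A morphism $f$ is surjective if and only if $Q(f)=U(f)$ is. So the equivalence matches the quotients of $\f$ with those of $T(V)$. The last assertion is the case $k=1$ of statement 2.
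\end{proof}

The quantum Lie operations of \cite{Kh} are the primitive elements of $T(V)$. Their number in each constitution is therefore the nullity of $\delta$ on $\f$, a matrix whose entries are linear in the $t_{ij}$.

\begin{corollary}\label{nich}
We have $\mathcal B(V)=Q(\n(t))$. In particular $\mathcal B(V)$ has the Hilbert series of $U(\n(t))$, and $\Tor^{\mathcal B(V)}_k(\C,\C)\cong H_k(\n(t),\C)$ for all $k$.
\end{corollary}

\begin{proof}
By Example \ref{ex2} and statement 2, both the generators and the primitive elements of $Q(\n(t))$ are given by $V$. This characterizes the Nichols algebra.
\end{proof}

Suppose that $\varepsilon(\alpha,\alpha)=1$ for all $\alpha$. Since $\Gamma\cap\mathbb Q=0$, no $p(\beta,\beta)$ is a root of unity other than $1$. So all hard super-letters have infinite height \cite[Section 4]{Kh}. Comparing Hilbert series, we see that $Q(\f/\jj)$ has exactly $\dim(\f/\jj)_\beta$ hard super-letters of constitution $\beta$.

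The next statement says that multiplicatively independent parameters are never exceptional.

\begin{corollary}
Fix integers $m^k_{ij}$ and signs $\sigma_{ij}=\sigma_{ji}$, and put $p_{ij}=\sigma_{ij}\prod_{k=1}^rq_k^{m_{ij}^k}$. The Hilbert series of $\mathcal B(V)$, and those of all the spaces $\Tor_k^{\mathcal B(V)}(\C,\C)$, are the same for all multiplicatively independent $q_1,\dots,q_r\in\C^*$.
\end{corollary}

\begin{proof}
Write $q_k=e^{2\pi i\gamma_k}$. Then $1,\gamma_1,\dots,\gamma_r$ are linearly independent over $\mathbb Q$, and $t_{ij}=\sum_k(m_{ij}^k+m_{ji}^k)\gamma_k$ is a logarithm, with parities $\sigma_{ii}$. Replacing all $\gamma_k$ by $s\gamma_k$, with $s\ne0$, rescales $t$. This does not change the Lie superalgebra $\n(t)$, up to a cocycle twist.

The functions $s\mapsto e^{2\pi is\gamma_k}$ are algebraically independent. So their values are algebraically independent over $\mathbb Q$ for all but countably many $s$. By Corollary \ref{nich} we may therefore assume that the $q_k$ are algebraically independent. Any two such tuples are conjugate under an automorphism of $\C$.
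\end{proof}

Now let $\g$ be the contragredient Lie superalgebra of a rational symmetric matrix $((\alpha_i,\alpha_j))$. Let $U_q(\g)$ be the quantum double of the corresponding Nichols algebra, where $q=e^{\pi i\hbar}$.

\begin{corollary}
If $q$ is not a root of unity and all $(\lambda,\alpha_i)$ are rational, then the simple modules of highest weight $\lambda$ over $\g$ and over $U_q(\g)$ have the same character.
\end{corollary}

\begin{proof}
Adjoin $\lambda$ to $\Lambda$ as a free generator, with $(\lambda,\lambda)=0$, and take $t=\hbar(\,,\,)$. Then $\Gamma\subset\hbar\mathbb Q$ meets $\Z$ trivially. By statement 3, the simple objects of lowest weight $\lambda$ correspond to each other. The Chevalley involution exchanges lowest and highest weights.
\end{proof}

For Kac--Moody algebras and generic $q$ this is the answer of \cite{EK6} to a question of Drinfeld. The integrable Kac--Moody case is in \cite{Ta}.

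\section{Combinatorial rank}

Let $I$ be a homogeneous Hopf ideal of $T(V)$, and put $I_0=0$. Let $I_{k+1}/I_k$ be the ideal generated by the primitive elements of $T(V)/I_k$ that lie in $I/I_k$. The \emph{combinatorial rank} of $T(V)/I$ is the least $k$ with $I_k=I$, or infinity if there is none. It is also the combinatorial rank of the associated character Hopf algebra. Kharchenko asked whether it can be infinite \cite[Section 3]{Kh}; see \cite{KA,Ar} for later work on this invariant. For a bi-ideal $\jj$ of $\f$, define the chain $\jj_k$ in the same way.

\begin{lemma}\label{rank}
If $\jj$ corresponds to $I$ in Corollary $\ref{lat}$, then $\jj_k$ corresponds to $I_k$ for all $k$.
\end{lemma}

\begin{proof}
A homogeneous primitive element is the same as a morphism from the free object on one primitive generator. These free objects correspond under $Q$, as in Corollary \ref{lat}. The ideal $\jj_{k+1}$ is the smallest bi-ideal containing $\jj_k$ that kills every such morphism to $\f/\jj_k$ whose composite with $\f/\jj_k\to\f/\jj$ is trivial. This description is preserved by the equivalence.
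\end{proof}

\begin{theorem}\label{inf}
Let $q^{1/2}\in\C^*$ not be a root of unity. Let $\dim V=4$, and let $(p_{ij})$ be the symmetric matrix with
\[
p_{ii}=p_{13}=p_{24}=-1,\qquad p_{12}=p_{34}=-q^{1/2},\qquad p_{23}=p_{41}=-q^{-1/2}.
\]
Then $\mathcal B(V)$ has infinite combinatorial rank.
\end{theorem}

This braiding belongs to the affine superalgebra $A(1,1)^{(1)}$, whose defining relations are known to be exceptional \cite{Ya}. The proof compares the chain $\jj_k$ with the derived series of a loop algebra.

\begin{proof}
Let $U_1,U_2,U_3$ be symplectic planes and $\s_k=\mathfrak{sl}(U_k)$. Put
\[
\s=\mathfrak{psl}(2|2)=\s_1\oplus\s_2\oplus(U_1\ot U_2\ot U_3).
\]
The algebra $\s_3$ acts on $\s$ by outer derivations that preserve the invariant form. Form the double extension \cite{MR}
\[
\g=\s_3\oplus\s\oplus\s_3^* .
\]
It has a nondegenerate invariant form, and $\g'=\s\oplus\s_3^*$ is a central extension of $\s$. The bracket of two odd elements has a component in each of $\s_1$, $\s_2$ and $\s_3^*$. The $k$-th component is a nonzero multiple of symmetrization in $U_k$ followed by contraction in the other two factors.

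Affinize $\g$, adding the usual centre and derivation. Let $\pm\omega_k$ be the weights of $U_k$, and let $\omega_0$ be the weight of the loop variable $u$. Put
\begin{align*}
\alpha_1&=-\omega_1+\omega_2+\omega_3,&\alpha_2&=\omega_1+\omega_2-\omega_3,\\
\alpha_3&=\omega_1-\omega_2+\omega_3,&\alpha_4&=\omega_0-\omega_1-\omega_2-\omega_3 .
\end{align*}
Every nonzero weight is a positive or a negative integral combination of the $\alpha_i$. We write $\mathfrak k_\pm$ for the positive and negative parts of the loop space of a subspace $\mathfrak k$.

The only nonzero products of the $\omega_k$ are $(\omega_1,\omega_1)=-(\omega_2,\omega_2)$. Hence
\[
t_{ii}=t_{13}=t_{24}=0,\qquad t_{12}=t_{34}=-t_{23}=-t_{41}.
\]
Scale the form so that $e^{\pi it_{12}}=q^{1/2}$. Then $t$ is a logarithm of $p$, all four generators are odd, and $\g_+\in\Lie_t$ has dual $\g_-$.

The algebra $\n=\g'_+$ is generated by its four vectors of height one. To see this, bracket the component of height $j$ with that of height one.
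\begin{itemize}
\item If $j$ is even, the loops in $\s_1$ already give all four vectors of height $j+1$.
\item If $j\equiv1\pmod4$, the six pairs of distinct $\alpha_i$ give the six even root vectors of height $j+1$.
\item If $j\equiv3\pmod4$, the pairs $\alpha_i$, $m\omega_0-\alpha_i$ give four vectors in a three-dimensional Cartan space. After rescaling the axes and the vectors, their coordinates are the signs of $\omega_1,\omega_2,\omega_3$ in $\alpha_i$. These vectors span.
\end{itemize}
The same calculation shows that $\s_-$ is generated in height $-1$.

So $\n$ is a Lie sub-bialgebra of $\g_+$ and a quotient of $\f$. Its dual is
\[
\n^*=\mathfrak a\ltimes\s_-,\qquad \mathfrak a=(\s_3)_- .
\]
The space $Z=(\s_3^*)_+$ is central in $\n$. It is a coideal, because its annihilator is the subalgebra $\s_-$. Both $\n/Z$ and its dual $\s_-$ are generated in height $\pm1$. As in Corollary \ref{nich}, it follows that $Q(\n/Z)=\mathcal B(V)$. Let $\jj$ be the kernel of $\f\to\n/Z$. It maps onto $Z$.

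Let $\mathfrak a^{(k)}$ be the derived series of $\mathfrak a$. Let $Z_k\subset Z$ be the annihilator of $\mathfrak a^{(k)}\ltimes\s_-$. It is a central bi-ideal, and $Z_0=0$. A primitive element of $\n/Z_k$ lying in $Z/Z_k$ vanishes on $\s_-$ and on $[\mathfrak a^{(k)},\mathfrak a^{(k)}]$. So it lies in $Z_{k+1}/Z_k$. By induction, $\jj_k$ maps into $Z_k$ for every $k$.

But $\mathfrak a$ contains $\mathfrak{sl}_2\ot u^{-1}\C[u^{-1}]$, which is not solvable. So $Z_k\ne Z$, and $\jj_k\ne\jj$, for all $k$. Lemma \ref{rank} completes the proof.
\end{proof}

\section{Conclusion}

For torsion-free parameters, Theorem \ref{main} identifies the Lie object behind a homogeneous character Hopf algebra. It is a Lie algebra together with a cobracket. The cobracket decides which ideals admit a quantification, and it determines the quantum operations and the combinatorial rank. Homogeneity is automatic for the ideal of relations when the characters of the generators are multiplicatively independent.

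Some hypothesis on torsion is necessary. If $\theta=1$ and $p_{11}$ is a primitive cube root of unity, then $\mathcal B(V)$ has dimension three. A finite dimensional enveloping algebra has dimension a power of two.

Two questions remain open. The first concerns quantifications with constants and other inhomogeneous relations, for which the operator $D$ of Section 4 is not available. The second concerns the hard super-letters themselves. We have shown that their number in each constitution is the classical one. We have not shown that, for torsion-free parameters, they are the same words as in the Hall--Shirshov basis of the Lie algebra. For the classical series this was proved in \cite{Kh}.

\end{document}
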